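\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Sharp Multi-Bubble Inequalities on Metric Measure Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}

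\begin{document}

\begin{abstract}
We prove that a partition of an $RCD(K,\infty)$ probability space, $K>0$, into any number of cells has at least the perimeter of the Gaussian simplicial cluster with the same volumes, and we characterize equality. This contains the isoperimetric theorem of Bakry--Ledoux and the Gaussian multi-bubble theorem of Milman--Neeman. For cells of equal volume in an $RCD^*(N-1,N)$-space, we obtain the sharp comparison with the round sphere. Both results follow from a sharp $L^1$-inequality for vector-valued Sobolev maps.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X,d)$ be a complete separable metric space, and let $m$ be a Borel probability measure with full support. The perimeter of a Borel set $E$ is
$$P(E):=\inf\Big\{\liminf_{j\to\infty}\int_X\Lip h_j\rd m:\ h_j \text{ locally Lipschitz},\ h_j\to 1_E\text{ in }L^1\Big\},$$
where $\Lip h$ is the point-wise Lipschitz constant. A \emph{$q$-partition} $\Omega=(\Omega_1,\dots,\Omega_q)$, $q\gs2$, is a decomposition of $X$ into disjoint Borel sets of positive measure. We look for the best lower bound of
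\begin{equation}\label{eq:per}
P(\Omega):=\frac12\sum_{i=1}^qP(\Omega_i)
\end{equation}
in terms of the volumes $m(\Omega):=(m(\Omega_1),\dots,m(\Omega_q))$ and a lower bound of the Ricci curvature.

For $q=2$ this is the isoperimetric problem, the $L^1$-counterpart of the spectral gap problem, and both are well understood. On manifolds, sharp spectral gaps go back to Lichnerowicz (see Bakry--Qian \cite{BQ} and its references), and sharp isoperimetric inequalities are due to L\'evy--Gromov \cite{Gr}, Bakry--Ledoux \cite{BL} and E.~Milman \cite{Mi}. The curvature-dimension conditions of Sturm \cite{St} and Lott--Villani \cite{LV}, and their Riemannian versions $RCD(K,\infty)$ and $RCD^*(K,N)$ \cite{AGS14,EKS}, allow one to ask the same questions on singular spaces. There the sharp spectral gap was obtained by Jiang--Zhang \cite{JZ}, and the sharp isoperimetric inequalities by Cavalletti--Mondino \cite{CM} and Ambrosio--Mondino \cite{AM}. Each of these theorems compares $X$ with a one-dimensional model.

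For $q\gs3$ the natural model has dimension $q-1$. Let $\gamma_\ell$ be the standard Gaussian measure on $\bR^\ell$, and let $c_1,\dots,c_q\in\bR^{\ell}$ be the vertices of a regular simplex with unit edges. A \emph{simplicial cluster} is a partition of the form
\begin{equation}\label{eq:cells}
S_i=\Big\{x\in\bR^\ell:\ a_i+\la c_i,x\ra=\max_j\big(a_j+\la c_j,x\ra\big)\Big\},\qquad a_i\in\bR.
\end{equation}
Every positive probability vector $v=(v_1,\dots,v_q)$ is the vector of Gaussian volumes of exactly one such partition. Its Gaussian perimeter does not depend on $\ell$, and we denote it by $I_q(v)$.

\begin{thm}[Milman--Neeman \cite{MN1}]\label{thm:MN}
Let $q\ls \ell+1$. Every $q$-partition $\Omega$ of $(\bR^\ell,\gamma_\ell)$ satisfies $P(\Omega)\gs I_q(\gamma_\ell(\Omega))$, with equality only for simplicial clusters.
\end{thm}

The proof in \cite{MN1} uses the regularity theory of minimizing clusters and the translations of $\bR^\ell$. The inequality passes to uniformly log-concave measures on $\bR^\ell$ by Caffarelli's contraction theorem \cite{Ca}, and multi-bubble problems on the Euclidean space and the round sphere are studied in \cite{MN2}. To our knowledge, no sharp comparison theorem for $q\gs3$ was known under a lower Ricci curvature bound, even for smooth manifolds. Our main result provides one for every $q$.

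\begin{thm}\label{thm:main}
Let $K>0$ and let $(X,d,m)$ be an $RCD(K,\infty)$-space with $m(X)=1$. Then every $q$-partition $\Omega$ of $X$ satisfies
\begin{equation}\label{eq:main}
P(\Omega)\gs\sqrt K\, I_q\big(m(\Omega)\big).
\end{equation}
Equality holds if and only if $(X,\sqrt K d,m)$ is isomorphic to a product $(\bR^{q-1},|\cdot|,\gamma_{q-1})\times X'$ in such a way that $\Omega_i=S_i\times X'$ up to null sets, for a simplicial cluster $(S_i)$.
\end{thm}

We deduce \eqref{eq:main} from an inequality for maps. For $f=(f^1,\dots,f^\ell)$ with components in $W^{1,2}(X)$, let $\Gamma[f]$ be the matrix $(\la\nabla f^i,\nabla f^j\ra)_{ij}$, and let $\|\nabla f\|_1:=\tr\sqrt{\Gamma[f]}$ be the sum of the singular values of the differential. For a probability measure $\nu$ on $\bR^\ell$ with finite second moment, put
\begin{equation}\label{eq:T}
T(\nu):=\sup\big\{\bE\la G,Y\ra:\ G\text{ has law }\gamma_\ell,\ Y\text{ has law }\nu\big\}.
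\end{equation}

\begin{thm}\label{thm:maps}
Let $X$ be as in Theorem \ref{thm:main}. For every $\ell\gs1$ and every $f\in W^{1,2}(X;\bR^\ell)$,
\begin{equation}\label{eq:maps}
\int_X\|\nabla f\|_1\rd m\gs\sqrt K\, T(f_\#m).
\end{equation}
\end{thm}

On $(\bR^\ell,\gamma_\ell)$, equality holds for every Sobolev map of the form $f=\nabla\psi$ with $\psi$ convex, since $\int\tr\nabla^2\psi\rd\gamma_\ell=\int\la x,\nabla\psi\ra\rd\gamma_\ell$. For $\ell=1$, \eqref{eq:maps} is the Bakry--Ledoux inequality integrated over the level sets of $f$. A bound on the dimension improves the constant.

\begin{cor}\label{cor:sphere}
Let $1<N<\infty$ and let $(X,d,m)$ be an $RCD^*(N-1,N)$-space with $m(X)=1$. Then \eqref{eq:main} and \eqref{eq:maps} hold with $\sqrt K$ replaced by
$$\kappa_N:=\int_0^\infty r^Ne^{-r^2/2}\rd r\Big/\int_0^\infty r^{N-1}e^{-r^2/2}\rd r.$$
In particular, if $N$ is an integer and $q\ls N+2$, every partition of $X$ into $q$ cells of equal volume has at least the perimeter of the partition of $\mathbb S^N$, with its normalized measure, into the Voronoi cells of a regular simplex with $q$ vertices centered at the origin.
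\end{cor}

The proof uses no regularity theory for minimizers. It follows the semigroup method of Bakry--\'Emery \cite{BE} and Bakry--Ledoux \cite{BL}. We show that $(\int_XI_q(H_t1_\Omega)\rd m)^2$ is a concave function of $1-e^{-2Kt}$, where $H_t$ is the heat flow (Theorem \ref{thm:concave}); this resembles Costa's concavity of the entropy power \cite{Co}. The Bochner inequality reduces the problem to a finite-dimensional statement, which is the key step: the functional $T$ of a discrete measure is concave in the Gram matrix of its atoms (Proposition \ref{prop:key}).

\begin{remark}
(1) The same argument gives a sharp inequality when the interface between $\Omega_i$ and $\Omega_j$ is weighted by $|c_i-c_j|$, for arbitrary points $c_i$ of a Euclidean space; see \eqref{eq:weighted}.

(2) Theorem \ref{thm:MN} is not used, so we also obtain a new proof of it.

(3) For unequal volumes, we do not claim that Corollary \ref{cor:sphere} gives the best constant in dimension $N$.
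\end{remark}

\section{Preliminaries}

Throughout the paper, $K>0$ and $m(X)=1$.

\subsection{Calculus on $RCD(K,\infty)$-spaces}

A space satisfies $RCD(K,\infty)$ if the relative entropy is $K$-convex on its Wasserstein space and its Cheeger energy is a quadratic form \cite{AGS14}. Examples are the complete weighted manifolds $(M,g,e^{-V}{\rm vol})$ with $Ric+\nabla^2V\gs Kg$, and all $RCD^*(K,N)$-spaces. Let $(X,d,m)$ be such a space. We write $\bV:=W^{1,2}(X)$, $\Gamma(h,h'):=\la\nabla h,\nabla h'\ra$ and $\Gamma(h):=|\nabla h|^2$. Let $\Delta$ be the Laplacian, $H_t=e^{t\Delta}$, and
$${\rm Test}(X):=\{h\in D(\Delta)\cap L^\infty:\ \Gamma(h)\in L^\infty,\ \Delta h\in\bV\}.$$

\begin{lem}[\cite{AGS14,AGS15,Sa}]\label{lem:heat} Let $t>0$.

{\rm(i)} There are probability measures $p_{t,x}$ with $H_th(x)=\int h\rd p_{t,x}$.

{\rm(ii)} If $h\in L^\infty$, then $H_th\in{\rm Test}(X)$ and $\Gamma(H_th)\ls\|h\|_\infty^2/(2t)$.

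{\rm(iii)} If $h\in\bV$, then $m$-a.e.
\begin{equation}\label{eq:heat}
|\nabla H_th|\ls e^{-Kt}H_t|\nabla h|,\qquad H_t(h^2)-(H_th)^2\ls\frac{1-e^{-2Kt}}{K}H_t\Gamma(h).
\end{equation}
For bounded Lipschitz $h$, the first inequality also holds with $\Lip(H_th)$ on the left.
\end{lem}

We need the self-improved form of the Bochner inequality.

\begin{thm}[Savar\'e \cite{Sa}, Gigli {\cite[\S3.3]{Gi}}]\label{thm:bochner}
Every $h\in{\rm Test}(X)$ has a Hessian $\Hess h$, which is a symmetric $2$-tensor in $L^2$. If $h,h'\in{\rm Test}(X)$, then $\Gamma(h,h')\in\bV\cap L^\infty$ and
\begin{equation}\label{eq:leib}
\mathrm d\Gamma(h,h')=\Hess h(\nabla h',\cdot)+\Hess h'(\nabla h,\cdot).
\end{equation}
Moreover, for every bounded Lipschitz function $\phi\gs0$,
\begin{equation}\label{eq:bochner}
\int_X\phi\,\Gamma(h,\Delta h)\rd m\ls-\int_X\Big(\frac12\Gamma(\phi,\Gamma(h))+\phi|\Hess h|^2+K\phi\,\Gamma(h)\Big)\rd m.
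\end{equation}
\end{thm}

Here is its matrix version. In this corollary and in the proof of Theorem \ref{thm:concave}, repeated indices are summed from $1$ to $n$.

\begin{cor}\label{cor:matrix}
Let $u=(u^1,\dots,u^n)$ have components in ${\rm Test}(X)$ and values in a compact set $\mathcal C\subset\bR^n$. Let $A$ be a smooth map from a neighborhood of $\mathcal C$ to the positive definite symmetric matrices. Put $\Gamma^{ij}:=\Gamma(u^i,u^j)$ and $B_i:=\partial_kA_{ij}(u)\,\mathrm du^j\otimes\mathrm du^k$. Then
\begin{equation}\label{eq:B}
\partial_kA_{ij}(u)\,\Gamma(u^k,\Gamma^{ij})=2\la\Hess u^i,B_i\ra,
\end{equation}
and, with $A_{ij}$ evaluated at $u$,
\begin{multline}\label{eq:matrix}
\int_XA_{ij}\Gamma(u^i,\Delta u^j)\rd m\\
\ls-\int_X\Big(\la\Hess u^i,B_i\ra+A_{ij}\la\Hess u^i,\Hess u^j\ra+KA_{ij}\Gamma^{ij}\Big)\rd m.
\end{multline}
\end{cor}

\begin{proof}
The identity \eqref{eq:B} follows from \eqref{eq:leib}. For \eqref{eq:matrix} we use Nash's decomposition into matrices of rank one. Given $y\in\mathcal C$, there is a basis $\{e_\alpha e_\alpha^T\}$ of the symmetric matrices whose sum is $A(y)$: take any basis of this form and apply a linear change of variables. The coordinates of $A$ in this basis are positive near $y$. By a partition of unity, $A=\sum_\alpha\phi_\alpha e_\alpha e_\alpha^T$ near $\mathcal C$, with finitely many constant vectors $e_\alpha$ and smooth functions $\phi_\alpha\gs0$. Apply \eqref{eq:bochner} to $h=\la e_\alpha,u\ra$ and $\phi=\phi_\alpha(u)$, sum over $\alpha$, and use \eqref{eq:B}.
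\end{proof}

The spectrum of $-\Delta$ is discrete, and its first non-zero eigenvalue is at least $K$ (see \cite{GKKO}). The rigidity of this spectral gap will be used only for the case of equality in Theorem \ref{thm:main}.

\begin{thm}[Gigli--Ketterer--Kuwada--Ohta \cite{GKKO}]\label{thm:split}
Let $K=1$. If $1$ is an eigenvalue of $-\Delta$ with multiplicity $k\gs1$, then $X$ is isomorphic to $(\bR^k,|\cdot|,\gamma_k)\times X'$ for some space $X'$, which may be a point.
\end{thm}

In this case the $k$ coordinates of the Gaussian factor are orthonormal eigenfunctions, so they span the eigenspace.

\subsection{Perimeter of partitions}

By the last assertion of Lemma \ref{lem:heat} and the density of bounded Lipschitz functions in $\bV$, the perimeter is also given by
\begin{equation}\label{eq:relax}
P(E)=\inf\Big\{\liminf_{j\to\infty}\int_X|\nabla h_j|\rd m:\ h_j\in\bV,\ h_j\to1_E\text{ in }L^2\Big\}.
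\end{equation}
For a $q$-partition with $P(\Omega)<\infty$, the area of the interface between $\Omega_i$ and $\Omega_j$ is
$$P_{ij}(\Omega):=\frac12\big(P(\Omega_i)+P(\Omega_j)-P(\Omega_i\cup\Omega_j)\big).$$

\begin{lem}\label{lem:per}
Let $P(\Omega)<\infty$, let $c_1,\dots,c_q\in\bR^\ell$, and let $f=\sum_ic_i1_{\Omega_i}$. Then $P(\Omega)=\sum_{i<j}P_{ij}(\Omega)$, and
$$\lim_{t\to0}\int_X\|\nabla H_tf\|_1\rd m=\sum_{i<j}|c_i-c_j|\,P_{ij}(\Omega).$$
\end{lem}

\begin{proof}
Since $H_t:L^2\to\bV$ is continuous, \eqref{eq:heat} and \eqref{eq:relax} give $\int|\nabla H_t1_E|\rd m\ls P(E)$. Using \eqref{eq:relax} again, we get
\begin{equation}\label{eq:heatper}
\lim_{t\to0}\int_X|\nabla H_t1_E|\rd m=P(E).
\end{equation}
Put $w_i:=\nabla H_t1_{\Omega_i}$, so that $\sum_iw_i=0$. For $i\ne j$, the positive and negative parts of $h=H_t(1_{\Omega_i}-1_{\Omega_j})$ converge to $1_{\Omega_i}$ and $1_{\Omega_j}$, and $|w_i-w_j|=|\nabla h^+|+|\nabla h^-|$. Hence $\liminf_{t\to0}\int|w_i-w_j|\rd m\gs P(\Omega_i)+P(\Omega_j)$. Together with \eqref{eq:heatper}, this shows that the non-negative function
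$$\delta(w):=\sum_{i<j}\big(|w_i|+|w_j|-|w_i-w_j|\big)$$
tends to $0$ in $L^1$ as $t\to0$.

If $\delta(w)=0$, then any two non-zero vectors among the $w_i$ point in opposite directions, so there are at most two of them. Let $\pi_{ij}(w):=\frac12(|w_i|+|w_j|-|w_i+w_j|)$, and let $F$ be either of the functions
$$\Big\|\sum_ic_i\otimes w_i\Big\|_1-\sum_{i<j}|c_i-c_j|\pi_{ij}(w),\qquad \frac12\sum_i|w_i|-\sum_{i<j}\pi_{ij}(w).$$
Then $F(w)=0$ whenever $\sum_iw_i=0$ and $\delta(w)=0$. Both $F$ and $\delta$ are continuous functions of the Gram matrix of $w$, and are homogeneous of degree one in $w$. By compactness, for every $\eps>0$ there is a constant $C_\eps$ such that $|F(w)|\ls\eps\sum_i|w_i|+C_\eps\delta(w)$ whenever $\sum_iw_i=0$. Thus $F(w)\to0$ in $L^1$. Since $\int\pi_{ij}(w)\rd m\to P_{ij}(\Omega)$ by \eqref{eq:heatper}, the lemma follows.
\end{proof}

\subsection{The Gaussian model}

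The functional $T$ in \eqref{eq:T} does not change when $\bR^\ell$ is embedded isometrically in a larger Euclidean space. It satisfies
\begin{equation}\label{eq:Tprop}
|T(\nu)-T(\nu')|\ls\sqrt\ell\,W_2(\nu,\nu'),\qquad 0\ls T(\nu)\ls\tr\sqrt{\Cov\nu}.
\end{equation}
The first inequality follows by gluing couplings. The last one is Gelbrich's bound \cite{Ge}: for every positive definite $M$ we have $2\bE\la G,Y-\bE Y\ra\ls\tr M+\tr(M^{-1}\Cov\nu)$, and we take $M=\sqrt{\Cov\nu}+\eps\,{\rm Id}$ with $\eps\to0$.

Fix $q\gs2$ and put $n:=q-1$. We identify positive probability vectors with points of
$$\cS:=\Big\{u\in\bR^n:\ u_1,\dots,u_n>0,\ u_q:=1-\sum_{i\ls n}u_i>0\Big\}.$$
For $a\in\bR^n$ we set $a_q:=0$ and
$$\psi_0(a):=\max_{1\ls i\ls q}a_i,\qquad\psi_\eps(a):=\eps\log\sum_{i=1}^qe^{a_i/\eps}\quad(\eps>0).$$
For $\eps\gs0$, $u\in\cS$ and a positive definite $n\times n$ matrix $\Sigma$, define
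$$\Phi_\eps(\Sigma,a):=\int\psi_\eps(a+\Sigma^{1/2}x)\rd\gamma_n(x),\qquad J_\eps(\Sigma,u):=\inf_{a\in\bR^n}\big(\Phi_\eps(\Sigma,a)-\la a,u\ra\big).$$
We omit the index when $\eps=0$. Clearly $J\ls J_\eps\ls J+\eps\log q$. For a symmetric matrix $C$ and a vector $b$, write $D_C:=\sum C_{ij}\partial_i\partial_j$ and $\partial_b:=\sum b_i\partial_i$. On $\Phi_\eps$, these operators and $\nabla$ act in the variable $a$.

\begin{lem}\label{lem:J}
Let $\eps\gs0$. The infimum defining $J_\eps$ is attained at a unique point $a=a(\Sigma,u)$, which is characterized by $\nabla\Phi_\eps=u$ and depends smoothly on $(\Sigma,u)$. The matrix $L:=\nabla^2\Phi_\eps$ at this point is positive definite, and $\nabla_u^2J_\eps=-L^{-1}$. For every symmetric $C$, the function $j(\theta):=J_\eps(\Sigma+2\theta C,u)$ satisfies $j'(0)=\tr(CL)$ and
\begin{equation}\label{eq:j2}
j''(0)=D_C^2\Phi_\eps-\la L^{-1}\nabla D_C\Phi_\eps,\nabla D_C\Phi_\eps\ra=\min_{b\in\bR^n}(D_C+\partial_b)^2\Phi_\eps.
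\end{equation}
\end{lem}

\begin{proof}
The function $\Phi_\eps$ is the convolution of a convex Lipschitz function with a Gaussian density, so it is smooth. Since $\psi_\eps$ is not affine along any line, the non-negative measure $\partial_b^2\psi_\eps$ is non-zero for $b\ne0$, and hence $\nabla^2\Phi_\eps>0$. Also $\Phi_\eps\gs\psi_0$ and
$$\psi_0(a)-\la a,u\ra=\sum_{i=1}^qu_i(\psi_0(a)-a_i)\gs\min_{i\ls q}u_i\cdot\max_i|a_i|.$$
So the minimizer exists, is unique, and is smooth by the implicit function theorem. From $\nabla_uJ_\eps=-a$ we get $\nabla^2_uJ_\eps=-L^{-1}$. The heat equation gives $\partial_\theta\Phi_\eps(\Sigma+2\theta C,a)=D_C\Phi_\eps$. Therefore $j'=D_C\Phi_\eps$ at the minimizer $a(\theta)$, and $La'+\nabla D_C\Phi_\eps=0$. A second differentiation gives \eqref{eq:j2}.
\end{proof}

The next lemma identifies $J$ and $L$ geometrically. For the regular simplex, this description of $\nabla^2I_q$ appears in \cite{MN1}.

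\begin{lem}\label{lem:model}
Let $c_1,\dots,c_q\in\bR^\ell$ be affinely independent, let $v\in\cS$, and put $\Sigma:=(\la c_i-c_q,c_j-c_q\ra)_{i,j\ls n}$. Let $S_i$ be the cells \eqref{eq:cells} with $a=a(\Sigma,v)$ for $\eps=0$, and let $\alpha_{ij}$ be the Gaussian area of $S_i\cap S_j$. Then $\gamma_\ell(S_i)=v_i$, all $\alpha_{ij}$ are positive, and
\begin{gather}
J(\Sigma,v)=T\Big(\sum_iv_i\delta_{c_i}\Big)=\sum_{i<j}|c_i-c_j|\,\alpha_{ij},\label{eq:JT}\\
\la Lb,b\ra=\sum_{i<j}\frac{\alpha_{ij}}{|c_i-c_j|}(b_i-b_j)^2\qquad(b\in\bR^n,\ b_q:=0).\label{eq:L}
\end{gather}
A pair $(G,Y)$ attains the supremum in \eqref{eq:T} if and only if $G\in S_i$ almost surely on $\{Y=c_i\}$, for every $i$.
\end{lem}

\begin{proof}
We have $\Phi(\Sigma,a)=\int\max_j(a_j+\la c_j,x\ra)\rd\gamma_\ell$, so $\partial_i\Phi=\gamma_\ell(S_i)$. By affine independence, each $S_i\cap S_j$ is a facet. When $a$ moves in the direction $b$, this facet moves out of $S_i$ with normal speed $(b_i-b_j)/|c_i-c_j|$, which gives \eqref{eq:L}. The inequality $\la c_i,x\ra\ls\max_j(a_j+\la c_j,x\ra)-a_i$ is an equality exactly on $S_i$. This proves the last assertion, and shows that $T=J=\sum_i\int_{S_i}\la c_i,x\ra\rd\gamma_\ell$. Finally, $\int_{S_i}x\rd\gamma_\ell=\sum_{j\ne i}\alpha_{ij}(c_i-c_j)/|c_i-c_j|$ by the divergence theorem.
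\end{proof}

In particular $J>0$, and $J(\Sigma,v)=I_q(v)$ when the simplex is regular with unit edges. By \eqref{eq:Tprop}, the first identity in \eqref{eq:JT} extends $J(\Sigma,\cdot)$ continuously to $\overline\cS$.

\section{Concavity of the Gaussian model}

This section is devoted to the following finite-dimensional statement.

\begin{prop}\label{prop:key}
For each $u\in\cS$, the function $\Sigma\mapsto J(\Sigma,u)^2$ is concave on the cone of positive definite matrices.
\end{prop}

We derive it from a Poincar\'e inequality with a matrix weight.

\begin{lem}\label{lem:key}
Let $z_1,\dots,z_{n+1}\in\bR^n$ be affinely independent, let $\beta_i\in\bR$, and let $\varphi(x):=\log\sum_ie^{\beta_i+\la z_i,x\ra}$. Then for every symmetric matrix $M$ there is $b\in\bR^n$ such that
$$\int(D_M+\partial_b)^2\varphi\rd\gamma_n\ls0.$$
\end{lem}

\begin{remark}
The matrix $g=\nabla^2\varphi$ is the Fubini--Study metric in logarithmic coordinates, and \eqref{eq:nakano} below is the classical Nakano semi-positivity of the tangent bundle of $\mathbb{CP}^n$. Passing from such a condition to a Poincar\'e inequality is H\"ormander's $L^2$-method, as used for matrix weights by Berndtsson \cite{Be}, Raufi \cite{Ra} and Cordero-Erausquin \cite{CE}. We give the complete argument. Geometrically, the lemma is a smoothed stability inequality for the flat partitions \eqref{eq:cells}; for equal interface weights, their stability was proved by Milman--Xu \cite{MX}.
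\end{remark}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Put $g:=\nabla^2\varphi$. We first claim that, at every point and for all $V_1,\dots,V_n\in\bR^n$,
\begin{equation}\label{eq:nakano}
\sum_{k,l}\big\la(\partial_lg\,g^{-1}\partial_kg-\partial_k\partial_lg)V_k,V_l\big\ra\gs0.
\end{equation}
Fix $x$. Consider the random vector which equals $z_i$ with probability $e^{\beta_i+\la z_i,x\ra-\varphi(x)}$, and let $Z$ be this vector minus its mean. The derivatives of $\varphi$ of order at least two are the cumulants of $Z$:
\begin{gather*}
g_{ij}=\bE[Z_iZ_j],\qquad\partial_kg_{ij}=\bE[Z_iZ_jZ_k],\\
\partial_k\partial_lg_{ij}=\bE[Z_iZ_jZ_kZ_l]-g_{ij}g_{kl}-g_{ik}g_{jl}-g_{il}g_{jk}.
\end{gather*}
In particular $g$ is positive definite, and all these functions are bounded on $\bR^n$. Let $V$ be the matrix with columns $V_k$, and put $R:=\la VZ,Z\ra$ and $W:=g^{1/2}Vg^{1/2}$. Then $\sum_k\partial_kg\,V_k=\bE[RZ]$, and
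$$\sum_{k,l}\la\partial_k\partial_lg\,V_k,V_l\ra=\Var R-\tr(W^TW)-\tr(W^2).$$
Every function on $n+1$ affinely independent points is affine. Hence $R-\bE R=\la y,Z\ra$ for some $y\in\bR^n$, and $\la g^{-1}\bE[RZ],\bE[RZ]\ra=\la gy,y\ra=\Var R$. So the left side of \eqref{eq:nakano} equals $\tr(W^TW)+\tr(W^2)=\frac12|W+W^T|^2$, which proves the claim.

Now let $\mathcal H$ be the Hilbert space of maps $F:\bR^n\to\bR^n$ with the scalar product $(F,F'):=\int\la gF,F'\ra\rd\gamma_n$. The formal adjoint of $-\partial_k$ is
$$\mathcal D_k:=\partial_k+g^{-1}\partial_kg-x_k,$$
and $\mathcal D_k\partial_l-\partial_l\mathcal D_k=\delta_{kl}-\partial_l(g^{-1}\partial_kg)$. Put $\cL:=\sum_k\mathcal D_k\partial_k$. For $U\in C_c^\infty(\bR^n;\bR^n)$, two integrations by parts give
\begin{multline*}
\|\cL U\|^2=\sum_{k,l}\|\partial_k\partial_lU\|^2+\sum_k\|\partial_kU\|^2\\
+\sum_{k,l}\int\big\la(\partial_lg\,g^{-1}\partial_kg-\partial_k\partial_lg)\partial_kU,\partial_lU\big\ra\rd\gamma_n.
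\end{multline*}
By \eqref{eq:nakano},
\begin{equation}\label{eq:hor}
\sum_k\|\partial_kU\|^2\ls\|\cL U\|^2.
\end{equation}

Suppose that $F\in\mathcal H$ is orthogonal to $\cL(C_c^\infty)$. By elliptic regularity, $F$ is smooth and $\cL F=0$. Testing with $\eta^2F$ for $\eta\in C_c^\infty(\bR^n)$ gives $\sum_k\|\eta\,\partial_kF\|^2\ls4\|\nabla\eta\|_\infty^2\|F\|^2$, so $F$ is constant. Thus the closure of $\cL(C_c^\infty)$ contains every map orthogonal to the constants.

Choose $b$ such that $F(x):=Mx+b$ is orthogonal to the constants. By \eqref{eq:hor},
$$(F,\cL U)=-\sum_k(\partial_kF,\partial_kU)\ls\Big(\sum_k\|\partial_kF\|^2\Big)^{1/2}\|\cL U\|.$$
Letting $\cL U\to F$, we obtain $\|F\|^2\ls\sum_k\|\partial_kF\|^2$, that is,
$$\int\Big(\la g(Mx+b),Mx+b\ra-\tr(MgM)\Big)\rd\gamma_n\ls0.$$
The left side is $\int(D_M+\partial_b)^2\varphi\rd\gamma_n$. Indeed, $\int x_kh\rd\gamma_n=\int\partial_kh\rd\gamma_n$ and $\int(x_kx_l-\delta_{kl})h\rd\gamma_n=\int\partial_k\partial_lh\rd\gamma_n$ for $h=g_{ij}$.
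\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\eps>0$, and fix $\Sigma$, $a$ and a symmetric matrix $C$. Lemma \ref{lem:key} applies to $\varphi(x)=\eps^{-1}\psi_\eps(a+\Sigma^{1/2}x)$ and $M=\Sigma^{-1/2}C\Sigma^{-1/2}$. It gives $\min_b(D_C+\partial_b)^2\Phi_\eps(\Sigma,a)\ls0$. By \eqref{eq:j2}, $J_\eps(\cdot,u)$ is concave, and so is its limit $J(\cdot,u)$.

Since $\psi_0$ is homogeneous of degree one, we have $J(\lambda\Sigma,u)=\sqrt\lambda\,J(\Sigma,u)$. Hence $J(\cdot,u)^2$ is positive, is homogeneous of degree one, and has convex superlevel sets. Such a function is concave.
\end{proof}

We will use the proposition in the following form.

\begin{cor}\label{cor:key}
Fix $\Sigma$ and regard $J$, $L$ and $A:=L^{-1}$, for $\eps=0$, as functions of $u\in\cS$. For every symmetric matrix $\Theta$,
\begin{equation}\label{eq:key}
\sum_{k,l}\Theta_{kl}\tr\Big(\big(\partial_k\partial_lA-2\,\partial_kA\,L\,\partial_lA\big)\Theta\Big)\gs\frac{(\tr A\Theta)^2}{J}.
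\end{equation}
\end{cor}

\begin{proof}
Fix $u$, put $C:=A(u)\Theta A(u)$, and keep $C$ constant below. Since
$$\partial_k\partial_lA=\partial_kA\,L\,\partial_lA+\partial_lA\,L\,\partial_kA-A(\partial_k\partial_lL)A,$$
the left side of \eqref{eq:key} is $-D_\Theta\tr(CL)$, with $D_\Theta$ acting in the variable $u$. Now $\tr(CL(u))=(D_C\Phi)(a(u))$, and the differential of $a(u)$ is $A$. So, at the fixed point,
$$D_\Theta\tr(CL)=D_C^2\Phi+\la\nabla D_C\Phi,D_\Theta a\ra.$$
Applying $D_\Theta$ to the identity $\nabla\Phi(a(u))=u$ gives $\nabla D_C\Phi+L\,D_\Theta a=0$. By \eqref{eq:j2}, the left side of \eqref{eq:key} is therefore $-j''(0)$, where $j(\theta)=J(\Sigma+2\theta C,u)$. Proposition \ref{prop:key} gives $-j''\gs(j')^2/j$, and $j'(0)=\tr(CL)=\tr(A\Theta)$.
\end{proof}

\section{Multi-bubble estimates for $RCD(K,\infty)$-spaces}

Let $(X,d,m)$ be an $RCD(K,\infty)$-space. For $f\in L^2(X;\bR^\ell)$ and $t>0$, define
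$$E_f(t):=\int_XT(f_\#p_{t,x})\rd m(x),\qquad s(t):=1-e^{-2Kt}.$$
By \eqref{eq:Tprop}, the integrands for two maps $f$ and $f'$ differ by at most $(\ell\,H_t|f-f'|^2)^{1/2}$. This gives their measurability, by approximation with maps taking finitely many values, and it gives
\begin{equation}\label{eq:cont}
|E_f(t)-E_{f'}(t)|\ls\sqrt\ell\,\|f-f'\|_{L^2}.
\end{equation}

\begin{thm}\label{thm:concave}
For every $f\in L^2(X;\bR^\ell)$, $E_f(t)^2$ is a concave function of $s(t)\in(0,1)$. In particular, $E_f(t)/\sqrt{s(t)}$ is non-increasing in $t$.
\end{thm}

\begin{proof}
Concavity is preserved under point-wise limits. By \eqref{eq:cont}, we may assume that $f=\sum_{i=1}^qc_i1_{\Omega_i}$ for a $q$-partition $\Omega$; the case of a constant map is trivial. Replacing $c_i$ by $(c_i,\eps e_i)\in\bR^{\ell+q}$, we may also assume that the $c_i$ are affinely independent. Fix $\Sigma$ as in Lemma \ref{lem:model} and write $J=J(\Sigma,\cdot)$. Then
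\begin{equation}\label{eq:EJ}
E_f(t)=\int_XJ(H_t1_\Omega)\rd m,\qquad1_\Omega:=(1_{\Omega_1},\dots,1_{\Omega_n}).
\end{equation}
Since $J$ is uniformly continuous on $\overline\cS$, it suffices to treat, for $0<\eps<1$,
$$E(t):=\int_XJ(u)\rd m,\qquad u=u_t:=(1-\eps)H_t1_\Omega+\eps\,m(\Omega).$$

The map $u$ takes values in a fixed compact subset of $\cS$, and its components belong to ${\rm Test}(X)$. The curve $t\mapsto u_t$ is smooth in $\bV^n$ for $t>0$, and $\Gamma[u]$ is bounded, locally uniformly in $t$. This justifies the differentiations below. Let $A=-\nabla^2J$, use the notation of Corollary \ref{cor:matrix}, and put $Q:=A_{ij}(u)\Gamma^{ij}$. Then
$$E'=\int_X\partial_iJ(u)\,\Delta u^i\rd m=\int_XQ\rd m$$
and
$$E''=\int_X\partial_kA_{ij}\,\Gamma^{ij}\Delta u^k\rd m+2\int_XA_{ij}\Gamma(u^i,\Delta u^j)\rd m.$$
We integrate the first term by parts, using $\partial_kA_{ij}(u)\Gamma^{ij}\in\bV$ and \eqref{eq:B}, and we apply \eqref{eq:matrix} to the second. This gives
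\begin{multline*}
E''+2KE'\ls-\int_X\Big(\partial_k\partial_lA_{ij}\,\Gamma^{kl}\Gamma^{ij}+4\la\Hess u^i,B_i\ra\\
+2A_{ij}\la\Hess u^i,\Hess u^j\ra\Big)\rd m.
\end{multline*}
Since $A=L^{-1}$ is positive definite, completing the square shows that the sum of the last two terms of the integrand is at least
$$-2L_{ij}\la B_i,B_j\ra=-2\,\Gamma^{kl}\tr\big(\partial_kA\,L\,\partial_lA\,\Gamma[u]\big).$$
By Corollary \ref{cor:key} with $\Theta=\Gamma[u]$, and by the Cauchy--Schwarz inequality,
$$E''+2KE'\ls-\int_X\frac{Q^2}{J(u)}\rd m\ls-\frac{(E')^2}{E}.$$
Thus $e^{2Kt}(E^2)'$ is non-increasing, which means that $E^2$ is concave in $s$. The second assertion follows because $E_f^2\gs0$.
\end{proof}

Next we evaluate the monotone quantity at both ends.

\begin{thm}\label{thm:two}
For every $f\in\bV^\ell$ and every $t>0$,
\begin{equation}\label{eq:two}
T(f_\#m)\ls\frac{E_f(t)}{\sqrt{s(t)}}\ls\frac1{\sqrt K}\int_X\|\nabla f\|_1\rd m.
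\end{equation}
\end{thm}

\begin{proof}
By the spectral gap, $H_t1_E\to m(E)$ in $L^2$ as $t\to\infty$. So $E_f(t)\to T(f_\#m)$ when $f$ takes finitely many values. By \eqref{eq:Tprop} and \eqref{eq:cont}, the same holds for all $f\in L^2$. The first inequality now follows from Theorem \ref{thm:concave}.

For $\tau>0$, apply the second inequality in \eqref{eq:heat} to $\la e,f\ra$ for all rational vectors $e$. We get, in the sense of matrices and for $m$-a.e. $x$,
$$\Cov(f_\#p_{\tau,x})\ls\frac{s(\tau)}K\,H_\tau\Gamma[f](x).$$
The function $\tr\sqrt{\cdot}$ is monotone and $\frac12$-H\"older on non-negative matrices. By Theorem \ref{thm:concave} and \eqref{eq:Tprop}, for $0<\tau<t$,
$$\frac{E_f(t)}{\sqrt{s(t)}}\ls\frac{E_f(\tau)}{\sqrt{s(\tau)}}\ls\frac1{\sqrt K}\int_X\tr\sqrt{H_\tau\Gamma[f]}\rd m.$$
Since $H_\tau\Gamma[f]\to\Gamma[f]$ in $L^1$ as $\tau\to0$, the second inequality follows.
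\end{proof}

Theorem \ref{thm:maps} is contained in \eqref{eq:two}. We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $P(\Omega)<\infty$. Put $v=m(\Omega)$, let $c_1,\dots,c_q\in\bR^\ell$ be arbitrary, and let $f=\sum_ic_i1_{\Omega_i}$. Apply \eqref{eq:two} to $H_\tau f$ and let $\tau\to0$. By Lemma \ref{lem:per}, \eqref{eq:Tprop} and \eqref{eq:cont},
\begin{equation}\label{eq:weighted}
T\Big(\sum_iv_i\delta_{c_i}\Big)\ls\frac{E_f(t)}{\sqrt{s(t)}}\ls\frac1{\sqrt K}\sum_{i<j}|c_i-c_j|\,P_{ij}(\Omega).
\end{equation}
From now on, let the $c_i$ form a regular simplex with unit edges. Then the left side is $I_q(v)$ and the right side is $P(\Omega)/\sqrt K$. This proves \eqref{eq:main}.

For the case of equality, we rescale so that $K=1$. If $X$ and $\Omega$ split as in the statement, then lifting Lipschitz functions from $\bR^{q-1}$ gives $P(\Omega)\ls I_q(v)$, so equality holds.

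Conversely, suppose that $P(\Omega)=I:=I_q(v)$. By \eqref{eq:weighted} and \eqref{eq:EJ},
\begin{equation}\label{eq:exact}
\int_XJ(H_t1_\Omega)\rd m=I\sqrt{1-e^{-2t}}\qquad\text{for all }t>0.
\end{equation}
Let $\zeta=(\zeta^1,\dots,\zeta^n)$, where $\zeta^i$ is the orthogonal projection of $1_{\Omega_i}$ onto $\ker(\Delta+1)$. By the spectral gap, $e^t(H_t1_\Omega-v)\to\zeta$ in $L^2$ as $t\to\infty$. Write $A=A(v)$ and $L=L(v)$. For $v+y\in\overline\cS$ we have
$$\Big|J(v+y)-I-\la\nabla J(v),y\ra+\frac12\la Ay,y\ra\Big|\ls|y|^2\omega(|y|),$$
where $\omega$ is bounded and $\omega(0+)=0$. Insert $y=H_t1_\Omega-v$, which has mean zero, integrate, and multiply by $e^{2t}$. The error tends to zero, because $e^{2t}|y|^2$ converges in $L^1$ and $y\to0$ in measure. Comparing with \eqref{eq:exact}, we find
\begin{equation}\label{eq:zeta}
\int_X\la A\zeta,\zeta\ra\rd m=I>0.
\end{equation}
Hence $1$ is an eigenvalue of $-\Delta$. By Theorem \ref{thm:split}, $X=\bR^k\times X'$, and the components of the projection $\xi:X\to\bR^k$ form an orthonormal basis of the eigenspace.

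Put $w_i:=\int_{\Omega_i}\xi\rd m$, so that $\zeta^i=\la w_i,\xi\ra$. Define $y_i:=\sum_{j\ls n}A_{ij}w_j\in\bR^k$ for $i\ls n$, and $y_q:=0$. Let $\alpha_{ij}$ be the interface areas of the simplicial cluster with volumes $v$, so that $\sum_{i<j}\alpha_{ij}=I$. By \eqref{eq:zeta} and \eqref{eq:L},
\begin{equation}\label{eq:y}
I=\sum_i\la y_i,w_i\ra=\sum_{i,j\ls n}L_{ij}\la y_i,y_j\ra=\sum_{i<j}\alpha_{ij}|y_i-y_j|^2.
\end{equation}
The pair $(\xi,\sum_iy_i1_{\Omega_i})$ is admissible in \eqref{eq:T}. Apply \eqref{eq:weighted} to the simplicial cluster in the Gaussian space, with the points $y_i$ in place of $c_i$. With the Cauchy--Schwarz inequality and \eqref{eq:y}, we obtain
$$I=\sum_i\la y_i,w_i\ra\ls T\Big(\sum_iv_i\delta_{y_i}\Big)\ls\sum_{i<j}\alpha_{ij}|y_i-y_j|\ls I.$$
All $\alpha_{ij}$ are positive, so equality in the last step forces $|y_i-y_j|=1$ for all $i\ne j$. Thus the $y_i$ form a regular simplex, and $k\gs q-1$. By Lemma \ref{lem:model}, equality in the first step means that $\Omega_i=\xi^{-1}(S_i)$ up to null sets, where $(S_i)$ is the simplicial cluster in $\bR^k$ defined by the $y_i$. This cluster is invariant under translations orthogonal to all $y_i-y_j$. Moving these $k-q+1$ directions into the factor $X'$ completes the proof.
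\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
By Ketterer's theorem \cite{Ke}, the Euclidean cone over $X$ with the measure $r^N\mathrm dr\otimes m$ is an $RCD^*(0,N+1)$-space. The function $r^2/2$ is $1$-convex along its geodesics. Multiplying the measure of an $RCD(0,\infty)$-space by $e^{-V}$, with $V$ continuous, bounded below and $1$-convex, gives an $RCD(1,\infty)$-space \cite{St,AGS14}. So the cone with the probability measure $\widehat m$ proportional to $e^{-r^2/2}r^N\mathrm dr\otimes m$ satisfies $RCD(1,\infty)$.

Let $f:X\to\bR^\ell$ be Lipschitz and put $F(r,x):=f(x)$. For $e\in\bR^\ell$ and $r>0$ we have $\Lip\la e,F\ra=r^{-1}\Lip\la e,f\ra$, and $\Lip\la e,f\ra=|\nabla\la e,f\ra|$ $m$-a.e. by \cite{Ch}. Since $N>1$, the function $r^{-2}$ is $\widehat m$-integrable, and a cut-off near the vertex shows that $F\in W^{1,2}$. Moreover $\Gamma[F]\ls r^{-2}\Gamma[f]$ and $F_\#\widehat m=f_\#m$. Theorem \ref{thm:maps} gives
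$$T(f_\#m)\ls\int r^{-1}\rd\widehat m\cdot\int_X\|\nabla f\|_1\rd m=\frac1{\kappa_N}\int_X\|\nabla f\|_1\rd m.$$
This extends to all $f\in\bV^\ell$ by density. By Lemma \ref{lem:per}, it implies $P(\Omega)\gs\kappa_NI_q(m(\Omega))$.

Finally, let $N$ be an integer and $q\ls N+2$. The simplicial cluster with equal volumes in $\bR^{N+1}$ is the cone over the partition of $\mathbb S^N$ in the statement. In polar coordinates, the perimeter of the latter is exactly $\kappa_NI_q(\frac1q,\dots,\frac1q)$.
\end{proof}

\end{document}
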